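\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Def*}{Definition}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\title{Semistable smoothings and the slopes of general curves on a projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a general curve of large degree on a smooth projective surface $S$ of characteristic $p$ has no locally exact regular differentials other than those of $S$. In particular, such a curve is ordinary if $S$ is. We deduce that, for every $p$, every symmetric Newton polygon and every Ekedahl-Oort type is realised, up to an ordinary summand, by smooth curves of every sufficiently large genus. We also show that every principally polarised abelian variety of dimension at most $p$ is an isogeny factor of a Jacobian with ordinary complement.
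\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic $p>0$. The slopes of Frobenius on its crystalline cohomology are governed by the de Rham-Witt complex. They are as simple as possible when $X$ is \emph{ordinary}, that is, when
\begin{equation*}
H^{j}(X,B\Omega^{i}_{X})=0\qquad\text{for all }i,j,
\end{equation*}
where $B\Omega^i_X$ is the sheaf of locally exact forms. For semistable varieties the same role is played by the Hyodo-Kato complex \cite{HK94}, whose overconvergent version was constructed by Gregory and Langer \cite{GL17}.

One purpose of the semistable theory is to compute the slopes of smooth varieties by degenerating them. The model is Illusie's theorem \cite{Ill90} that a general complete intersection in $\mathbb{P}^{n}$ is ordinary; see \cite{Kob75} for the earlier result on Hasse-Witt matrices. A hypersurface is degenerated to a union of two hypersurfaces of smaller degree, and the induction ends with linear spaces. If $\mathbb{P}^{n}$ is replaced by an arbitrary variety, this induction has no starting point, because the slopes of the components are unknown.

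We overcome this difficulty for curves, by showing that the non-ordinary parts of two components can be made to cancel in the smoothing. Write
\begin{equation*}
B(X):=H^{0}(X,B\Omega^{1}_{X}).
\end{equation*}
A smooth projective curve $C$ is ordinary if and only if $B(C)=0$.

\begin{Theorem}\label{intro main}
Let $S$ be a smooth projective connected surface over $k$, let $\cO_S(1)$ be very ample and let $M$ be any line bundle. For all sufficiently large $d$ and a general $C\in|M(d)|$, restriction is an isomorphism
\begin{equation*}
B(S)\xrightarrow{\ \sim\ }B(C).
\end{equation*}
In particular, $C$ is ordinary if and only if $B(S)=0$, and this holds if $S$ is ordinary.
\end{Theorem}

There is no restriction on $p$ and no liftability hypothesis. It follows that every ordinary projective variety of dimension at least two contains ordinary complete intersection curves (Corollary \ref{complete intersections}).

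Since $S$ is arbitrary, Theorem \ref{intro main} can also be used to prescribe the non-ordinary part of a Jacobian. It is a long-standing problem to decide which Newton polygons and which $p$-torsion group schemes occur for smooth curves. We show that there is no restriction once an ordinary summand is allowed.

\begin{Theorem}\label{intro Newton}
Let $A$ be a principally polarised abelian variety of dimension $n$ over $k$, and let $\xi$ be a symmetric Newton polygon of height $2n$. For every sufficiently large $g$ the following hold.
\begin{enumerate}
\item[(a)] There is a smooth projective connected curve $C$ of genus $g$ over $k$ with
\begin{equation*}
J(C)[p]\cong A[p]\times(\mathbb{Z}/p\times\mu_{p})^{g-n}.
\end{equation*}
\item[(b)] There is a smooth projective connected curve $C$ of genus $g$ over $k$ such that the slopes of $H^{1}_{\mathrm{cris}}(C/W(k))$ are those of $\xi$, together with $g-n$ further slopes $0$ and $g-n$ further slopes $1$.
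\end{enumerate}
\end{Theorem}

The earlier results of this kind known to us concern non-ordinary parts of small dimension \cite{Pri09}, \cite{AP14}, or polygons built from special families of cyclic covers \cite{LMPT22}. The closest general result is due to Pries and Ulmer \cite{PU22}. They realise $A[p]$ as a direct factor of the $p$-torsion of a Jacobian, but the complement is in general not ordinary. Their theorem is an input to ours. If $p\geq n$ we can also prescribe the abelian variety itself:

\begin{Theorem}\label{intro abelian}
Let $A$ be a principally polarised abelian variety of dimension $n\leq p$ over $k$. For every sufficiently large $g$ there are a smooth projective connected curve $C$ of genus $g$, an ordinary abelian variety $A'$, and an isogeny $A\times A'\rightarrow J(C)$ of degree prime to $p$.
\end{Theorem}

To prove Theorem \ref{intro main}, we compute the derivative of Frobenius along a smoothing of a nodal curve $D_{1}\cup D_{2}$. It is a bilinear form on $B(D_{1})\oplus B(D_{2})$. When two nodes approach a point of tangency, the form acquires a pole of rank one, which measures the difference of the two differentials at that point. Hence $\dim B(C)$ is eventually constant as a function of $d$. This constancy forces the value of an exact differential on a tangent vector to be independent of the curve, so the differential comes from $S$. Differentiating the Hasse-Witt matrix is a classical device (see \cite{Kob75}), and the rank one terms are analogous to Schiffer variations. The surfaces used for Theorem \ref{intro Newton} come from the Godeaux-Serre construction, in Raynaud's form for finite group schemes \cite{Ray79}.

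The method treats cohomology in degree one only. We do not settle whether general hypersurface sections of an ordinary variety of dimension at least three are ordinary.

We use the standard properties of the Cartier operator, of Dieudonn\'{e} modules and of deformations of nodes without further comment. The word ``general'' always refers to a dense Zariski open set, so all results apply over $\overline{\mathbb{F}}_{p}$.

\section{Locally exact differentials}

For a reduced connected projective $k$-scheme $X$, let $F$ be the Frobenius of $H^{1}(X,\cO_X)$ and put
\begin{equation*}
a(X):=\dim\ker F=\dim H^{1}_{\mathrm{fppf}}(X,\alpha_{p})=\dim\Hom(\alpha_{p},\Pic_X).
\end{equation*}
If $X$ is smooth, the sequence $0\rightarrow\cO_X\xrightarrow{F}\cO_X\xrightarrow{d}B\Omega^1_X\rightarrow0$ gives a $p$-linear bijection $\ker F\rightarrow B(X)$. If $X$ is a smooth curve, $B(X)$ is the kernel of the Cartier operator on $H^0(X,\Omega^1_X)$, and so it is also the annihilator of the image of $F$ under Serre duality.

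\begin{Lemma}\label{nodal}
Let $C$ be a connected nodal projective curve with normalisation $\tilde{C}$. Then pullback gives a $p$-linear bijection $\ker F\rightarrow B(\tilde{C})$, and the annihilator of the image of $F$ under Serre duality on $C$ is $B(\tilde{C})$.
\end{Lemma}
\begin{proof}
The map $H^{1}(C,\cO)\rightarrow H^{1}(\tilde{C},\cO)$ is surjective. Its kernel is $H^{1}(\Gamma,\mathbb{F}_{p})\otimes k$, where $\Gamma$ is the dual graph, and $F$ is bijective on it. So $F$ has the same kernel and cokernel for $C$ as for $\tilde{C}$.
\end{proof}

In a flat projective family of reduced connected curves, the spaces $H^{1}(\cO)$ form a vector bundle, and $a$ is the corank of the matrix of Frobenius. Hence $a$ is upper semicontinuous. In a smooth family over a reduced base on which $a$ is constant, the spaces $B(C)$ form a subbundle of the bundle of regular differentials, namely the kernel of the relative Cartier operator.

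From now on $S$ is a smooth projective connected surface with a very ample line bundle $\cO_S(1)$.

\begin{Def*}
For a very ample line bundle $L$ on $S$, let $a(L)$ be the value of $a$ on a general member of $|L|$. For $\delta\geq0$, let $a(L,\delta)\in\mathbb{N}\cup\{\infty\}$ be the infimum of $a$ over the integral members of $|L|$ which have $\delta$ nodes and no other singularities.
\end{Def*}

Thus $a(L)=a(L,0)$ is the minimum of $a$ over all reduced members. The loci involved are constructible, so these numbers do not change when $k$ is replaced by an algebraically closed extension.

Applying semicontinuity and Lemma \ref{nodal} to the union of two general curves gives $a(L_{1}\otimes L_{2})\leq a(L_{1})+a(L_{2})$. For every fixed line bundle $M$ we therefore have
\begin{equation}\label{linear growth}
a(M(d))=O(d)\qquad(d\rightarrow\infty).
\end{equation}

\section{The variation of Frobenius}

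Let $f\in H^{0}(S,L)$ define a connected nodal curve $C$. Choose affine open subsets $U,U'$ of $S$ which cover $C$, such that $U'$ contains no node. Let $\omega\in B(\tilde{C})$. Represent the corresponding class in $\ker F$ by the restriction of a function $\Xi$ on $U\cap U'$. Then
\begin{equation}\label{cocycle}
\Xi^{p}=G-G'+\gamma f
\end{equation}
for functions $G$ on $U$ and $G'$ on $U'$, and a section $\gamma$ of $L^{-1}$ on $U\cap U'$. Both $dG$ and $dG'$ pull back to $\omega$. Differentiating \eqref{cocycle} gives
\begin{equation}\label{gamma}
dG'-dG=\gamma\,df\qquad\text{in }\Omega^1_{S}|_{C}.
\end{equation}
For $h\in H^{0}(S,L)$ and $\eta\in B(\tilde{C})$, put
\begin{equation*}
Q_{h}(\omega,\eta):=\sum_{x}\Res_{x}(h\gamma\eta),
\end{equation*}
where $x$ runs over the points of $\tilde{C}$ which do not lie over $U'$. Up to a fixed sign, this is the Serre pairing of $\eta$ with the \v{C}ech class $[h\gamma]\in H^{1}(C,\cO)$.

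\begin{Lemma}\label{first order}
$Q_{h}$ is a bilinear form on $B(\tilde{C})$, independent of the choices and linear in $h$. Suppose that $f_{t}\in H^{0}(S,L)[[t]]$ satisfies $f_{t}\equiv f+th\bmod t^{2}$. Then the geometric generic fibre $C'$ of $\{f_{t}=0\}$ satisfies
\begin{equation*}
a(C')\leq a(C)-\rank Q_{h}.
\end{equation*}
\end{Lemma}
\begin{proof}
Let $\mathcal{C}=\{f_{t}=0\}$. In a basis of the free module $H^{1}(\mathcal{C},\cO)$, write $F(v)=\Phi(t)v^{(p)}$, where $v^{(p)}$ is obtained by raising the coordinates to the $p$-th power. Let $v$ be the class of $\Xi$ and let $v_{0}$ be its value at $t=0$. Then $v^{(p)}\equiv v_{0}^{(p)}\bmod t^{2}$. On $\mathcal{C}$ we have $f\equiv-th\bmod t^{2}$, so \eqref{cocycle} gives $F(v)\equiv-t[h\gamma]\bmod t^{2}$. Therefore
\begin{equation*}
\Phi'(0)\,v_{0}^{(p)}=-[h\gamma].
\end{equation*}
By Lemma \ref{nodal}, the map $\omega\mapsto v_{0}^{(p)}$ is a linear isomorphism from $B(\tilde{C})$ to $\ker\Phi(0)$, and $B(\tilde{C})$ is dual to $\operatorname{coker}\Phi(0)$. So $Q_{h}$ is, up to sign, the form attached to
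\begin{equation*}
\Phi'(0):\ker\Phi(0)\rightarrow\operatorname{coker}\Phi(0).
\end{equation*}
The rank of $\Phi(t)$ is at least the rank of $\Phi(0)$ plus the rank of this map.
\end{proof}

Now let $L=L_{1}\otimes L_{2}$ and $f=f_{1}f_{2}$, where the curves $D_{j}=\{f_{j}=0\}$ are smooth and meet transversally. Write $\omega=(\omega_{1},\omega_{2})$ and $\eta=(\eta_{1},\eta_{2})$. Choose $1$-forms $\Omega_{j}$ on $U$ and $\Omega'_{j}$ on $U'$ which pull back to $\omega_{j}$ on $D_{j}$, and put $\theta=\Omega_{1}-\Omega_{2}$.

A section of $\Omega^1_S|_{D_{j}}$ which pulls back to zero on $D_{j}$ is uniquely divisible by $df_{j}$. We may therefore define
\begin{equation*}
T_{1}:=\sum_{x\in D_{1}\setminus U'}\Res_{x}\left(\frac{h}{f_{2}}\cdot\frac{\Omega'_{1}-\Omega_{1}}{df_{1}}\cdot\eta_{1}\right),
\end{equation*}
and $T_{2}$ by exchanging the indices. At a node $x$, trivialise $L_{1}$ and $L_{2}$, and let $\partial_{j}\in T_{x}D_{j}$ be the vectors with $df_{2}(\partial_{1})=df_{1}(\partial_{2})=1$.

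\begin{Lemma}\label{formula}
We have
\begin{equation*}
Q_{h}(\omega,\eta)=T_{1}+T_{2}+\sum_{x\in D_{1}\cap D_{2}}h(x)\big(\theta(\partial_{2})\eta_{1}(\partial_{1})-\theta(\partial_{1})\eta_{2}(\partial_{2})\big).
\end{equation*}
\end{Lemma}
\begin{proof}
On $D_{1}$ we have $df=f_{2}\,df_{1}$, so \eqref{gamma} reads
\begin{equation*}
\gamma=\frac{dG'-\Omega'_{1}}{f_{2}\,df_{1}}+\frac{\Omega'_{1}-\Omega_{1}}{f_{2}\,df_{1}}+\frac{\Omega_{1}-dG}{f_{2}\,df_{1}}.
\end{equation*}
Multiply by $h\eta_{1}$ and sum the residues over $D_{1}\setminus U'$. The first term is regular on $D_{1}\cap U'$, so it contributes zero by the residue theorem. The second contributes $T_{1}$.

The third term is regular on $D_{1}\cap U\supset D_{1}\setminus U'$, except for simple poles at the nodes. At a node $x$, the value of $(\Omega_{1}-dG)/df_{1}$ is $(\Omega_{1}-dG)(\partial_{2})$. This equals $\theta(\partial_{2})$, because $dG$ and $\Omega_{2}$ agree on $T_{x}D_{2}$. Since $\Res_{x}(\eta_{1}/f_{2})=\eta_{1}(\partial_{1})$, the contribution is $h(x)\theta(\partial_{2})\eta_{1}(\partial_{1})$. The computation on $D_{2}$ is the same, with $-\theta$ in place of $\theta$.
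\end{proof}

\subsection{Tangent components}

We now let pairs of nodes collide.

\begin{Proposition}\label{tangent}
Let $L_{1},L_{2}$ be very ample, let $L=L_{1}\otimes L_{2}$, and let $D_{j}\in|L_{j}|$ be smooth with $a(D_{2})=a(L_{2})$. Suppose that $D_{1}$ and $D_{2}$ meet with multiplicity two at $x_{1},\ldots,x_{r}$, where $r\geq1$, and transversally elsewhere. Let $y_{1},\ldots,y_{\delta}$ be some of the transversal intersection points, and put $\Sigma=\{x_{1},\ldots,x_{r},y_{1},\ldots,y_{\delta}\}$. Assume that, for $N\in\{L_{2},L\}$ and every $y\in S(k)$, the map
\begin{equation*}
H^{0}(S,N)\rightarrow\bigoplus_{x\in\Sigma\cup\{y\}}N/\fm_{x}^{2}N
\end{equation*}
is surjective. Choose a nonzero common tangent vector $v_{i}$ at $x_{i}$, and define linear forms on $B(D_{1})\oplus B(D_{2})$ by
\begin{equation*}
\ell_{i}(\omega_{1},\omega_{2})=\omega_{1}(v_{i})-\omega_{2}(v_{i}).
\end{equation*}
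Then $a(L,\delta)\leq\dim\bigcap_{i}\ker\ell_{i}$.
\end{Proposition}
\begin{proof}
\emph{Separating the points of tangency.} Let $R=k[[s]]$, let $K$ be an algebraic closure of $k((s))$, and put $\mathcal{D}_{1}=D_{1}\otimes R$. Choose a local parameter $z_{i}$ of $D_{1}$ at $x_{i}$, and let $x_{i}(s)\in D_{1}(R)$ be the point $z_{i}=s$. The divisor
\begin{equation*}
Z=\sum_{i}\big(x_{i}+x_{i}(s)\big)+\sum_{j}y_{j}
\end{equation*}
on $\mathcal{D}_{1}$ is finite and flat over $R$. By Nakayama's lemma, $H^{0}(S,L_{2})\otimes R$ surjects onto $H^{0}(Z,L_{2})$. So an equation of $D_{2}$ lifts to a section $f_{2}$ over $R$ which vanishes on $Z$. It defines a smooth family $\mathcal{D}_{2}$. Near $x_{i}$ we have
\begin{equation}\label{two roots}
f_{2}|_{\mathcal{D}_{1}}=(\text{unit})\cdot z_{i}(z_{i}-s).
\end{equation}
Hence $C=(\mathcal{D}_{1}\cup\mathcal{D}_{2})_{K}$ is nodal, and its nodes come from $R$-points.

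Since $a(D_{2})$ is minimal, $a$ is constant in the family $\mathcal{D}_{2}$. The kernels of the relative Cartier operators thus give a free $R$-module $\mathcal{B}$ of pairs of relative differentials, with
\begin{equation*}
\mathcal{B}\otimes K=B(\tilde{C}),\qquad\mathcal{B}/s\mathcal{B}=B(D_{1})\oplus B(D_{2}).
\end{equation*}

\emph{The polar part of $Q_{h}$.} Choose $I$ such that $(\ell_{i})_{i\in I}$ is a basis of the span of the $\ell_{i}$. Choose $h\in H^{0}(S,L)$ vanishing at the $y_{j}$, such that $h|_{D_{1}}$ has a simple zero at $x_{i}$ for $i\in I$, and vanishes to order at least two at $x_{i}$ for $i\notin I$. We evaluate $Q_{h}$ on $\omega,\eta\in\mathcal{B}$ using Lemma \ref{formula} over $K$.

Let $U\subset S$ be an affine neighbourhood of $D_{1}\cap D_{2}$ on which $L_{1}$, $L_{2}$ and $\Omega^{2}_S$ are trivial. Let $U'\subset S_{R}$ be the complement of a hypersurface which contains $\mathcal{D}_{1}\cap\mathcal{D}_{2}$ and avoids the finite set $(D_{1}\cup D_{2})\setminus U$. Then $U_{R}$ and $U'$ are affine and cover $\mathcal{D}_{1}\cup\mathcal{D}_{2}$, and we can choose the forms $\Omega_{j},\Omega'_{j}$ over $R$. Up to sign, $T_{j}$ is the trace of a \v{C}ech class in $H^{1}(\mathcal{D}_{j},\Omega^1_{\mathcal{D}_{j}/R})$. Hence $T_{j}\in R$.

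Let $\nu$ generate $\Omega^{2}_S$ on $U$. Define vector fields $\xi_{j}$ by $df_{j}\wedge\alpha=\alpha(\xi_{j})\nu$ for all $1$-forms $\alpha$, and put $u=df_{2}(\xi_{1})$. Then $\xi_{j}$ generates the relative tangent bundle of $\mathcal{D}_{j}$ over $U$. At a node we have $\partial_{1}=\xi_{1}/u$ and $\partial_{2}=-\xi_{2}/u$, so the node contributes
\begin{equation*}
-\frac{h}{u^{2}}\big(\theta(\xi_{2})\eta_{1}(\xi_{1})-\theta(\xi_{1})\eta_{2}(\xi_{2})\big).
\end{equation*}
The bracket lies in $R$. There are three kinds of node.
\begin{itemize}
\item If the node reduces to a transversal intersection point, then $u$ is a unit and the contribution lies in $R$.
\item At $x_{i}$ the contribution is zero, because $h(x_{i})=0$.
\item At $x_{i}(s)$, the function $u$ has valuation one by \eqref{two roots}. The valuation of $h$ is one for $i\in I$, and at least two otherwise. Modulo $s$, both $\xi_{1}$ and $\xi_{2}$ are nonzero multiples of $v_{i}$, so the bracket reduces to a fixed nonzero multiple of $\ell_{i}(\omega)\ell_{i}(\eta)$.
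\end{itemize}
It follows that $sQ_{h}$ takes values in $R$ on $\mathcal{B}$, and that
\begin{equation*}
sQ_{h}\equiv\sum_{i\in I}c_{i}\,\ell_{i}\otimes\ell_{i}\pmod{s}\qquad\text{with }c_{i}\in k^{\times}.
\end{equation*}
Therefore $\rank Q_{h}\geq|I|$.

\emph{Smoothing.} Work over $K$, and replace $h$ by a general section of $L$ vanishing at the $y_{j}$. We still have $\rank Q_{h}\geq|I|$, and now $h$ vanishes at no other node of $C$.

Over the completion of $H^{0}(S_{K},L)$ at an equation $f$ of $C$, each node $x$ deforms as $zw=t_{x}$, where $dt_{x}$ is a nonzero multiple of evaluation at $x$. The evaluations at the $y_{j}$ are independent. So there is an arc $f_{t}\equiv f+th\bmod t^{2}$ along which all $t_{y_{j}}$ vanish. It preserves the nodes $y_{j}$ and smooths the others.

Its geometric generic fibre $C'$ is integral, because $C$ stays connected when it is normalised at the $y_{j}$. Lemma \ref{first order} gives
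\begin{equation*}
a(L,\delta)\leq a(C')\leq a(D_{1})+a(D_{2})-|I|=\dim\bigcap_{i}\ker\ell_{i}.\qedhere
\end{equation*}
\end{proof}

\section{Comparison of linear systems}

By \eqref{linear growth}, only $O(d)$ differentials have to be detected on a general curve of degree $d$. We show that the number of tangencies at our disposal is quadratic in $d$.

\begin{Def*}
Let $m\geq1$. A finite set $\Sigma\subset S(k)$ is $m$-separated if it imposes independent conditions on $H^{0}(S,\cO_S(2m))$ and $\mathcal{I}_{\Sigma}(2m)$ is globally generated. A line bundle $L$ is $m$-positive if $L(-6m-3p)$ is globally generated.
\end{Def*}

An $m$-positive bundle is very ample, and a tensor product of $m$-positive bundles is $m$-positive. For fixed $M$, the bundle $M(d)$ is $m$-positive with $m=d/6-O(1)$.

\begin{Lemma}\label{interpolation}
A general set of at most $m^{2}$ points is $m$-separated. If $\Sigma$ is $m$-separated, $L$ is $m$-positive and $\Sigma'$ consists of at most three points outside $\Sigma$, then the map
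\begin{equation}\label{jets}
H^{0}(S,L)\rightarrow\bigoplus_{x\in\Sigma}L/\fm_{x}^{3}L\ \oplus\ \bigoplus_{y\in\Sigma'}L/\fm_{y}^{p}L
\end{equation}
is surjective.
\end{Lemma}
\begin{proof}
Being $m$-separated is an open condition, so one example of each cardinality suffices. Choose general sections $u_{1},\ldots,u_{m},w_{1},\ldots,w_{m}$ of $\cO_S(1)$, so that no three have a common zero. Choose a point $x_{ij}$ in each set $\{u_{i}=w_{j}=0\}$, and let $\Sigma$ be any set of these points. The product
\begin{equation*}
P_{ij}=\prod_{i'\neq i}u_{i'}\prod_{j'\neq j}w_{j'}
\end{equation*}
vanishes at every chosen point except $x_{ij}$, and has no zero on $\{u_{i}=w_{j}=0\}$. This proves independence. It also shows that suitable multiples of $P_{ij}$ by sections of $\cO_S(2)$ generate $\mathcal{I}_{\Sigma}(2m)$ along $\{u_{i}=w_{j}=0\}$. At all remaining points, use multiples of $\prod u_{i}$ or of $\prod w_{j}$.

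For \eqref{jets}, consider products $q^{3}bc$, where $q$, $b$ and $c$ are sections of $\cO_S(2m)$, $\cO_S(3p)$ and $L(-6m-3p)$, and $c$ has no zero on $\Sigma\cup\Sigma'$. Taking $q$ to vanish at all but one point of $\Sigma$ gives surjectivity onto the first sum. Next take $q$ vanishing on $\Sigma$ and nowhere on $\Sigma'$. These products map to zero in the first sum. They surject onto the second, since the jets of $b$ modulo $\fm^{p}$ can be prescribed at three points.
\end{proof}

Let $P\rightarrow S$ be the bundle of tangent lines of $S$. Let $L_{1},L_{2}$ be $m$-positive and let $r+\delta\leq m^{2}$. Consider tuples
\begin{equation*}
(\tau_{1},\ldots,\tau_{r},\,y_{1},\ldots,y_{\delta},\,D_{1},D_{2}),
\end{equation*}
where $\tau_{i}\in P$ lies over $x_{i}$, the points $x_{i},y_{j}$ are distinct and form an $m$-separated set $\Sigma$, and both $D_{1}\in|L_{1}|$ and $D_{2}\in|L_{2}|$ contain all the $y_{j}$ and all the length two subschemes defined by the $\tau_{i}$. By \eqref{jets}, these tuples form a fibre product $\mathcal{Y}$ of two projective bundles over a dense open subset of $P^{r}\times S^{\delta}$. In particular, $\mathcal{Y}$ is irreducible.

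\begin{Lemma}\label{general}
At a general point of $\mathcal{Y}$ the following hold.
\begin{enumerate}
\item[(i)] The curves $D_{1},D_{2}$ are smooth. They meet with multiplicity two at the $x_{i}$ and transversally elsewhere.
\item[(ii)] We have $a(D_{j})=a(L_{j})$. If $a(L_{j})\leq r$, then evaluation is an isomorphism $B(D_{j})\rightarrow\bigoplus_{i\leq a(L_{j})}\tau_{i}^{\vee}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Fix the $\tau_{i}$ and $y_{j}$. By \eqref{jets}, being singular at a given point outside $\Sigma$ is a condition of codimension three, and being singular at a point of $\Sigma$ is a nontrivial condition. So general $D_{1},D_{2}$ are smooth. Fix such a $D_{1}$. Tangency to $D_{1}$ at a given point outside $\Sigma$ is a condition of codimension two on $D_{2}$, and excess contact at a point of $\Sigma$ is a nontrivial condition. This proves (i).

A smooth curve determines its tangent lines. So $\mathcal{Y}$ dominates the irreducible variety of smooth members of $|L_{j}|$ with $r+\delta$ marked points. Thus $D_{j}$ is general and the $x_{i}$ are general points on it, which gives (ii).
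\end{proof}

\begin{Corollary}\label{monotone}
If $L_{1},L_{2}$ are $m$-positive and $a(L_{2})+1+\delta\leq m^{2}$, then
\begin{equation*}
a(L_{1}\otimes L_{2},\delta)\leq a(L_{1}).
\end{equation*}
\end{Corollary}
\begin{proof}
Apply Proposition \ref{tangent} to a general point of $\mathcal{Y}$, with $r=a(L_{2})+1$. By Lemma \ref{general}(ii), the projection $\bigcap_i\ker\ell_{i}\rightarrow B(D_{1})$ is injective.
\end{proof}

\section{Comparison with the ambient surface}

We now prove Theorem \ref{intro main}, together with a version for nodal curves which will let us prescribe the genus.

\begin{Theorem}\label{main}
Let $M$ be a line bundle on $S$. For all sufficiently large $d$:
\begin{enumerate}
\item[(a)] the map $B(S)\rightarrow B(C)$ is an isomorphism for general $C\in|M(d)|$;
\item[(b)] $a(M(d),\delta)\leq a(S)$ for all $0\leq\delta\leq d^{2}/200$.
\end{enumerate}
\end{Theorem}
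\begin{proof}
Put $a_{d}=a(\cO_S(d))$. By \eqref{linear growth} and Corollary \ref{monotone}, there is an $e_{0}$ such that
\begin{equation*}
a_{d+e}\leq a_{d}\qquad\text{whenever }d\geq e\geq e_{0}.
\end{equation*}
Let $a_{\infty}$ be the minimum of $a_{d}$ over $d>e_{0}$. Every large integer is a sum of copies of $e_{0}$ and $e_{0}+1$, so $a_{d}=a_{\infty}$ for all large $d$. Proposition \ref{descent} below, applied to $L=\cO_S(d)$ with $d$ large, shows that $a_{\infty}\leq a(S)$.

Now write $M(d)=L_{1}\otimes L_{2}$, with $L_{1}=\cO_S(\lceil d/2\rceil)$ and $L_{2}=M(\lfloor d/2\rfloor)$. Both factors are $m$-positive with $m^{2}=d^{2}/144-O(d)$, and $a(L_{2})=O(d)$. Corollary \ref{monotone} gives (b).

For (a), note that a nonzero $1$-form on $S$ is nonzero on a general tangent line. So evaluation on $a(S)$ general tangent lines is injective on $B(S)$. As in the proof of Lemma \ref{general}, a general $C\in|M(d)|$ is tangent to such a collection of lines. Hence $B(S)\rightarrow B(C)$ is injective. It is bijective by (b) with $\delta=0$.
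\end{proof}

The following proposition completes the proof.

\begin{Proposition}\label{descent}
Let $L$ be $m$-positive. If $a(L)<m^{2}$ and $a(L^{\otimes2})\geq a(L)$, then $a(L)\leq a(S)$.
\end{Proposition}
\begin{proof}
Put $a=a(L)$, and form $\mathcal{Y}$ with $L_{1}=L_{2}=L$, $r=a+1$ and $\delta=0$. At a general point of $\mathcal{Y}$, the space $\bigcap_i\ker\ell_{i}$ injects into $B(D_{1})$. By Proposition \ref{tangent} its dimension is at least $a$. Therefore
\begin{equation}\label{same image}
B(D_{1})\text{ and }B(D_{2})\text{ have the same image in }\tau_{1}^{\vee}\oplus\cdots\oplus\tau_{a+1}^{\vee}.
\end{equation}

Fix general $\tau_{1},\ldots,\tau_{a}$, and let $\Sigma$ be the set of underlying points. Let $\Lambda$ be the variety of smooth members of $|L|$ tangent to these lines. Let $\Lambda^{\circ}\subset\Lambda$ be the dense open subset on which $B(D)\rightarrow\bigoplus_{i\leq a}\tau_{i}^{\vee}$ is an isomorphism. Fix $v\in\bigoplus_{i\leq a}\tau_{i}^{\vee}$, and for $D\in\Lambda^{\circ}$ let $\omega_{D}\in B(D)$ be its preimage. We shall find $\sigma\in B(S)$ with $\sigma|_{D}=\omega_{D}$ for all $D\in\Lambda^{\circ}$. Since $v$ is arbitrary, this proves the proposition.

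\emph{Construction of $\sigma$.} Let $\mathcal{D}\rightarrow\Lambda$ be the universal curve, and let $\pi:\mathcal{D}\rightarrow P$ send $(D,x)$ to $T_{x}D$. Let $\mathcal{N}$ be the line bundle on $P$ with fibre $\tau^{\vee}$ at $\tau$. Then $\pi^{\ast}\mathcal{N}=\Omega^1_{\mathcal{D}/\Lambda}$, and the $\omega_{D}$ form a regular section $\omega$ of this bundle over $\Lambda^{\circ}$.

Let $P^{\circ}$ be the part of $P$ over $S\setminus\Sigma$. By \eqref{jets}, $\pi^{-1}(P^{\circ})$ is open in a projective bundle over $P^{\circ}$. Statement \eqref{same image} says that $\omega$ is constant on the general fibre of this bundle. Hence $\omega=\pi^{\ast}\sigma$ for a rational section $\sigma$ of $\mathcal{N}$.

\emph{The section $\sigma$ is regular.} Suppose that it has a pole along a prime divisor $\Delta\subset P$. Since $P\setminus P^{\circ}$ has codimension at least two, we can choose $\tau\in\Delta\cap P^{\circ}$. Choose $\tau'\in P^{\circ}\setminus\Delta$ over a different point of $S$. By \eqref{jets} and the dimension count of Lemma \ref{general}, some $D_{0}\in\Lambda$ is tangent to both $\tau$ and $\tau'$.

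The divisor $\pi^{-1}(\Delta)$ meets the irreducible fibre $D_{0}$ and does not contain it. So a component through the point of $D_0$ given by $\tau$ dominates $\Lambda$. As $\pi$ is smooth over $P^{\circ}$, the section $\pi^{\ast}\sigma$ has a pole along this component. This contradicts the regularity of $\omega$ over $\Lambda^{\circ}$. Thus
\begin{equation*}
\sigma\in H^{0}(P,\mathcal{N})=H^{0}(S,\Omega^1_S).
\end{equation*}

\emph{The form $\sigma$ is locally exact.} The Cartier operator kills $\sigma|_{D}$ for $D\in\Lambda^{\circ}$, and hence for all $D\in\Lambda$. Let $y\notin\Sigma$, choose local parameters $z,w$ at $y$, and expand
\begin{equation*}
\sigma=\sum\alpha_{ij}z^{i}w^{j}\,dz+\sum\beta_{ij}z^{i}w^{j}\,dw.
\end{equation*}
For each $c\in k$, \eqref{jets} and the same dimension count give a curve $D\in\Lambda$ whose branch at $y$ is $w=cz^{p-1}+O(z^{p})$. The coefficient of $z^{p-1}dz$ in $\sigma|_{D}$ is
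\begin{equation*}
\alpha_{p-1,0}+c\,(\alpha_{01}-\beta_{10}),
\end{equation*}
with an additional term $c^{2}\beta_{01}$ if $p=2$. It vanishes for all $c$, because $\sigma|_{D}$ is locally exact. So $\alpha_{01}=\beta_{10}$, which says that $d\sigma$ vanishes at $y$.

Hence $\sigma$ is closed, and we may apply the Cartier operator of $S$ to it. The resulting form restricts to zero on every $D\in\Lambda$. The tangent lines of these curves are dense in $P$, so that form is zero. Therefore $\sigma\in B(S)$.
\end{proof}

\begin{Corollary}\label{complete intersections}
Every smooth projective connected variety $X$ of dimension at least two contains smooth complete intersection curves $C$ such that $B(X)\rightarrow B(C)$ is an isomorphism. If $X$ is ordinary, these curves are ordinary.
\end{Corollary}
\begin{proof}
Cut $X$ down to a smooth surface $S$ by hypersurfaces of large degree. By Serre duality and Serre vanishing, $H^{1}(X,\cO)\rightarrow H^{1}(S,\cO)$ is an isomorphism, and so $B(X)\cong B(S)$. Now apply Theorem \ref{main}(a).
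\end{proof}

Note that $B(S)$ cannot be replaced by the space of exact forms coming from the Albanese variety. A supersingular Enriques surface in characteristic two has trivial Albanese variety and $a(S)=1$, so its general curves of large degree are not ordinary. The next section exploits this phenomenon.

\section{The Newton polygons of Jacobians}

For a commutative group scheme $G$ of finite type over $k$, put $a(G)=\dim\Hom(\alpha_{p},G)$. For finite $G$, let $G^{\vee}$ be the Cartier dual and $\mathbb{D}(G)$ the covariant Dieudonn\'{e} module. We use four known results.

\begin{enumerate}
\item[(1)] If $X$ is smooth, projective and connected and $G$ is finite, then $H^{1}_{\mathrm{fppf}}(X,G^{\vee})=\Hom(G,\Pic_{X})$, functorially in $X$ (\cite{Mil80}, III.4).
\item[(2)] For such $X$ there is a functorial injection $\mathbb{D}(\Pic_{X}[p])\rightarrow H^{1}_{\mathrm{dR}}(X)$. For a curve it is an isomorphism of Dieudonn\'{e} modules (\cite{Oda69}, \S5). In that case the cup product corresponds, up to sign, to the Weil pairing, and $F$ and $V$ are adjoint for it.
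\item[(3)] If $A$ is a principally polarised abelian variety over $k$, there are a smooth projective connected curve $C_{0}$ and an embedding $A[p]\hookrightarrow J(C_{0})[p]$ on whose image the Weil pairing is nondegenerate. This follows from the polarised form of the main theorem of \cite{PU22}.
\item[(4)] Every Newton polygon $\xi$ has a minimal $p$-divisible group $H(\xi)$, additive in $\xi$. A $p$-divisible group with $p$-torsion isomorphic to $H(\xi)[p]$ is isomorphic to $H(\xi)$ \cite{Oor05}. If $\xi$ is symmetric, then $H(\xi)$ is the $p$-divisible group of a principally polarised abelian variety \cite{Oor04}.
\end{enumerate}

The following lemma adapts the Godeaux-Serre-Raynaud construction so that the surface contains a given curve.

\begin{Lemma}\label{Godeaux}
Let $G$ be a finite commutative group scheme, $C_{0}$ a smooth projective connected curve, and $\iota:G\rightarrow\Pic_{C_{0}}$ a homomorphism. Then $C_{0}$ lies on a smooth projective connected surface $S$ such that $a(S)=a(G)$ and $\iota$ factors through $\Pic_{S}$.
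\end{Lemma}
\begin{proof}
Let $T\rightarrow C_{0}$ be the $G^{\vee}$-torsor attached to $\iota$ by (1). Let $E$ be a faithful representation of $G^{\vee}$ containing a trivial summand. Let $\mathbb{P}$ be the projective space of linear maps $k^{N}\rightarrow E$, and let $\mathbb{P}^{\circ}$ be the open subset of surjections. An element fixing a point of $\mathbb{P}^{\circ}$ acts on $E$ by a scalar, which must be $1$. So $G^{\vee}$ acts freely on $\mathbb{P}^{\circ}$, in the scheme-theoretic sense.

Take $N$ large. Then $\mathbb{P}\setminus\mathbb{P}^{\circ}$ has codimension at least three, and a twist of the vector bundle $T\times^{G^{\vee}}E$ is generated by $N$ sections. These sections give an equivariant map $T\rightarrow\mathbb{P}^{\circ}$. Together with an embedding $C_{0}\hookrightarrow\mathbb{P}^{3}$, it yields
\begin{equation*}
C_{0}\hookrightarrow X^{\circ}:=(\mathbb{P}^{\circ}/G^{\vee})\times\mathbb{P}^{3}\ \subset\ X:=(\mathbb{P}/G^{\vee})\times\mathbb{P}^{3}.
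\end{equation*}
Here $X$ is projective, and $X^{\circ}$ is smooth by flat descent of regularity.

Intersect $X$ with $\dim X-2$ general hypersurfaces of large degree containing $C_{0}$. The resulting surface $S$ avoids $X\setminus X^{\circ}$ for reasons of dimension. It is smooth, because a general hypersurface section of large degree through a smooth curve in a smooth variety of dimension at least three is smooth \cite{KA79}. The preimage $\tilde{S}\subset\mathbb{P}\times\mathbb{P}^{3}$ of $S$ is a $G^{\vee}$-torsor extending $T$.

The scheme $\tilde{S}$ is a complete intersection of ample divisors. Its Koszul resolution gives $H^{0}(\tilde{S},\cO)=k$ and $H^{1}(\tilde{S},\cO)=0$. In particular $S$ is connected, and $\iota$ factors through $\Pic_S$ by (1). Moreover $H^{1}_{\mathrm{fppf}}(\tilde{S},\alpha_{p})=0$, so $H^{1}_{\mathrm{fppf}}(S,\alpha_{p})$ is computed by the \v{C}ech complex of $\tilde{S}\rightarrow S$. The terms of this complex are $\alpha_{p}(\tilde{S}\times(G^{\vee})^{j})=\alpha_{p}((G^{\vee})^{j})$. Its first cohomology group is therefore $\Hom(G^{\vee},\alpha_{p})=\Hom(\alpha_{p},G)$.
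\end{proof}

\begin{proof}[Proof of Theorem \ref{intro Newton}]
Put $G=A[p]$. Choose $C_{0}$ by (3) and $S$ by Lemma \ref{Godeaux}, and put $M=\cO_{S}(C_{0})$. The arithmetic genus $g_{d}$ of the members of $|M(d)|$ tends to infinity, and $g_{d}-g_{d-p}=O(d)$. So every large integer $g$ can be written as
\begin{equation*}
g=g_{d}-\delta,\qquad p\mid d,\quad0\leq\delta\leq d^{2}/200,
\end{equation*}
with $d$ large. By Theorem \ref{main}(b), there is an integral member of $|M(d)|$ with $\delta$ nodes whose normalisation $C$ satisfies
\begin{equation}\label{a bound}
a(C)\leq a(S)=a(G).
\end{equation}
The curve $C$ has genus $g$.

By (2) we have maps $\mathbb{D}(G)\rightarrow H^{1}_{\mathrm{dR}}(S)\rightarrow H^{1}_{\mathrm{dR}}(C)$. Since $p\mid d$, the first Chern class of $\cO_S(d)$ vanishes in de Rham cohomology. For $x,y\in\mathbb{D}(G)$ it follows that
\begin{equation*}
\int_{C}x\cup y=\int_{S}x\cup y\cup c_{1}(M(d))=\int_{S}x\cup y\cup c_{1}(M)=\int_{C_{0}}x\cup y.
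\end{equation*}
The last pairing is nondegenerate by the choice of $C_{0}$. So $\mathbb{D}(G)$ embeds in $H^{1}_{\mathrm{dR}}(C)$ as a nondegenerate Dieudonn\'{e} submodule. Its orthogonal complement is stable under $F$ and $V$, and hence
\begin{equation*}
J(C)[p]\cong G\times G'
\end{equation*}
with $G'$ self-dual. By \eqref{a bound}, $a(G')=0$. Thus $G'$ has no local-local part, so $G'\cong(\mathbb{Z}/p\times\mu_{p})^{g-n}$. This proves (a).

For (b), apply (a) to a principally polarised abelian variety with $p$-divisible group $H(\xi)$. Then $J(C)[p]$ is the $p$-torsion of the minimal group
\begin{equation*}
H(\xi)\times(\mathbb{Q}_{p}/\mathbb{Z}_{p}\times\mu_{p^{\infty}})^{g-n}.
\end{equation*}
By (4), $J(C)[p^{\infty}]$ is isomorphic to this group.
\end{proof}

\section{Comparison with a given abelian variety}

\begin{proof}[Proof of Theorem \ref{intro abelian}]
Multiplying $A$ by ordinary elliptic curves if necessary, we may assume that $2\leq n\leq p$. Let $\Theta$ represent the principal polarisation, and choose $b\geq3$ prime to $p$. Let $S\subset A$ be a smooth intersection of $n-2$ members of $|b\Theta|$, and put $\cO_{S}(1)=\cO_{S}(b\Theta)$. The inverse of an ample line bundle on $A$ has cohomology only in degree $n$. So $H^{1}(A,\cO)\cong H^{1}(S,\cO)$, and $a(S)=a(A)$.

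Apply Theorem \ref{main}(b) with $M=\cO_{S}$ and $d$ prime to $p$. As in the previous proof, for every large $g$ we obtain a smooth curve $C$ of genus $g$ with $a(C)\leq a(A)$, mapping birationally onto a curve of class $d\,b^{n-1}\Theta^{n-1}$ in $A$.

Identify $A$ with its dual by the polarisation, and consider the composite
\begin{equation*}
A\xrightarrow{\ i\ }J(C)\xrightarrow{\ q\ }A
\end{equation*}
of pullback and pushforward. On $\ell$-adic cohomology it is determined by the class of the curve, and $\Theta^{n-1}/(n-1)!$ induces the inverse of the polarisation form. So $qi$ is multiplication by $\pm(n-1)!\,d\,b^{n-1}$, which is prime to $p$.

Let $A'$ be the reduced identity component of $\ker q$. Then $A\times A'\rightarrow J(C)$ is an isogeny whose kernel is killed by this integer, so its degree is prime to $p$. Consequently
\begin{equation*}
a(A)+a(A')=a(C)\leq a(A).
\end{equation*}
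Hence $a(A')=0$, and $A'$ is ordinary.
\end{proof}

\end{document}
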